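\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cT{\mathcal T}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\cG{\mathcal G}
\def\ssm{\smallsetminus}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Aut}{Aut}

\title[Finiteness of transitive pseudo-Anosov flows]{Finiteness of transitive pseudo-Anosov flows on closed $3$-manifolds}
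\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Finiteness Conjecture: every closed $3$-manifold carries only finitely many transitive pseudo-Anosov flows up to orbit equivalence. This was known for hyperbolic manifolds, and for graph manifolds up to passing to a finite cover. We attach combinatorial transition data to each JSJ piece of a flow and show that they determine the free homotopy classes of closed orbits, up to automorphisms and a finite ambiguity. On hyperbolic pieces we bound these data using a theorem of Bowden and Colin. Singular orbits are controlled by degree one maps.
\end{abstract}

\maketitle

\section{Introduction}

The Finiteness Conjecture states that a closed $3$-manifold carries only finitely many transitive pseudo-Anosov flows up to orbit equivalence (see, e.g., \cite[Conjecture 1.1]{Li26}). On Sol and Seifert manifolds the flows are described by classical work of Plante, Ghys and Barbot (see \cite{BF13}). In general, a theorem of Barthelm\'e, Frankel and Mann \cite{BFrM25} reduces the conjecture to a question about the free homotopy classes of closed orbits. This approach gave finiteness for Reeb Anosov flows \cite{BM24} and for flows without perfect fits \cite{BTZ26}. Recently Gabai and Li \cite{GL26} proved the conjecture for closed hyperbolic manifolds, and Bowden and Colin \cite{BC26} gave a contact geometric proof for Anosov flows on those manifolds.

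Less is known for toroidal manifolds. Bowden and Colin show that only finitely many sets of conjugacy classes of a hyperbolic JSJ piece arise as the periodic classes of an Anosov flow. Barthelm\'e and Paulet \cite{BP26} prove that the transitive flows on a graph manifold, and more generally those that are skew on each hyperbolic piece, fall into finitely many classes \emph{after lifting to a finite cover}. They ask whether the cover can be removed:

\begin{ques}[\cite{BP26}]\label{q:cover}
Do transitive pseudo-Anosov flows on $M$ with orbit equivalent lifts to a fixed finite cover fall into finitely many orbit equivalence classes?
\end{ques}

We answer this question, and we remove both the cover and the hypothesis on hyperbolic pieces.

\begin{thmintro}\label{t:main}
Every closed $3$-manifold carries only finitely many transitive pseudo-Anosov flows up to orbit equivalence.
\end{thmintro}

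\subsection{Precise statement of results}

Let $G=\pi_1(M)$. The \emph{free homotopy data} of a flow $\phi$ is the set $\cP(\phi)$ of elements $g\in G$ such that $g$ or $g^{-1}$ is freely homotopic to a closed orbit, possibly traversed several times.

The flow crosses the boundary of a JSJ piece along entering and exiting annuli, whose lifts we call \emph{bands}. The \emph{transition data} of the piece record the bands, which entering bands are joined to which exiting bands by orbits, and the periodic classes in the piece (Definition~\ref{d:data}). Our first result says that only the hyperbolic pieces matter.

\begin{thmintro}\label{t:glue}
Let $\Phi$ be a family of pseudo-Anosov flows on a closed $3$-manifold $M$. Suppose that on each hyperbolic JSJ piece their transition data fall into finitely many isomorphism classes. Then the sets $\cP(\phi)$, $\phi\in\Phi$, lie in finitely many $\Aut(G)$-orbits.
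\end{thmintro}

For graph manifolds the hypothesis is empty, so Theorem~\ref{t:glue} and \cite{BFrM25} already give Theorem~\ref{t:main} in that case, with no contact geometry. Theorem~\ref{t:glue} also settles Question~\ref{q:cover}.

\begin{corintro}\label{c:cover}
If the lifts of a family of transitive pseudo-Anosov flows to a finite cover of $M$ fall into finitely many orbit equivalence classes, then so do the flows themselves.
\end{corintro}

In the contact approach, the two contact structures of an Anosov flow are each known only up to Dehn twists, and the twists need not agree \cite{BC26}. These twists do not change the periodic classes inside a hyperbolic piece. We show that those classes already control the orbits that pass \emph{through} the piece.

\begin{thmintro}\label{t:hyp}
Let $H<G$ be the group of a hyperbolic JSJ piece. Anosov flows on $M$ with the same set $\cP(\phi)\cap H$ have only finitely many transition data on that piece, up to isomorphism.
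\end{thmintro}

Together with Theorem~\ref{t:glue} and \cite{BC26}, this gives the following.

\begin{thmintro}\label{t:anosov}
The free homotopy data of the Anosov flows on a closed $3$-manifold, transitive or not, lie in finitely many $\Aut(G)$-orbits.
\end{thmintro}

To deduce Theorem~\ref{t:main}, we blow up the singular orbits and embed their exterior in a non-transitive Anosov flow on another closed manifold. We must show that only finitely many such manifolds occur. For atoroidal $M$, finiteness of singular links is due to Li \cite{Li26}, using a normal form theorem of Gabai that assumes atoroidality. We instead dominate these manifolds by a finite list of manifolds and apply a theorem of Liu \cite{Liu20}.

For non-transitive flows, Theorems~\ref{t:glue} and~\ref{t:anosov} concern only the free homotopy data. We do not prove that such flows are finite in number up to orbit equivalence.

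Several ideas come from earlier work. Bands and Proposition~\ref{p:passage} adapt the order on lines of lozenges of \cite{BP26}, which goes back to \cite{BM24,BFeM}. Detecting linking by products of large powers comes from \cite{BM24,BFrM25}. Lemma~\ref{l:basic} is a relative version of a theorem of Brunella \cite{Bru93}, proved with chains of lozenges as in \cite{BBM24}. The link in Proposition~\ref{p:link} is built in the manner of Dunwoody's tracks \cite{Dun85}. A doubling trick for pseudo-Anosov flows is also used in \cite{BC26}.

\subsection*{Outline}
Section~\ref{s:prelim} collects the results that we use. Section~\ref{s:data} introduces transition data. Theorem~\ref{t:glue} and Corollary~\ref{c:cover} are proved in Section~\ref{s:glue}, and Theorems~\ref{t:hyp} and~\ref{t:anosov} in Section~\ref{s:hyp}. Section~\ref{s:sing} deals with singular orbits, and Section~\ref{s:end} proves Theorem~\ref{t:main}.

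\section{Preliminaries}\label{s:prelim}

Pseudo-Anosov flows are topological, as in \cite{BM25}, and Anosov flows are smooth. Every transitive pseudo-Anosov flow is orbit equivalent to a smooth one \cite{Sha25}, \cite[Theorem 5.11]{AT24}. On a Sol manifold all pseudo-Anosov flows are virtually suspensions and have the same free homotopy data \cite{BF13}. Our results then follow from Theorem~\ref{t:BFM} below, so we exclude this case.

\subsection{The orbit space}

The group $G$ acts on the orbit space $\cQ=\widetilde M/\widetilde\phi$, a plane with two transverse singular foliations. We write $s(x)$ and $u(x)$ for the stable and unstable leaves through $x$. A \emph{$u$-line} is a chain of lozenges in which consecutive lozenges share an unstable side and which is crossed from end to end by stable leaves. An \emph{$s$-line} is defined symmetrically. We use the following standard facts \cite{Fen98,BM25}.

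\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} A nontrivial element that preserves a leaf fixes exactly one point $x$ on it. It contracts one of $s(x),u(x)$ and expands the other. Point stabilizers are cyclic. The set $\cP(\phi)$ consists of the nontrivial elements with a fixed point, and it is closed under taking roots.
\item\label{Q2} If $g\ne1$ fixes a point and all its half-leaves, then $\Fix(g)$ is the vertex set of a tree whose edges are the $g$-invariant lozenges. A stable leaf meeting $u(c)$ and $u(c')$, with $c,c'\in\Fix(g)$, crosses every lozenge on the path from $c$ to $c'$, and this path is a $u$-line.
\item\label{Q3} Two nonseparated stable leaves contain periodic points joined by a $u$-line of even length. An infinite family of nonseparated leaves bounds a \emph{scalloped region}, which can be written both as a bi-infinite $u$-line and as a bi-infinite $s$-line. Every bi-infinite line is of this form. An element of $\cP(\phi)$ preserving a scalloped region has a power fixing all corners of one of its two lines.
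\item\label{Q4} There is no infinite product region, that is, no properly embedded trivially foliated half-strip.
\end{enumerate}
The same statements hold with stable and unstable exchanged.

\begin{thm}[{\cite[Theorem 1.3]{BFrM25}, see also \cite{BFeM}}]\label{t:BFM}
The transitive pseudo-Anosov flows on $M$ whose free homotopy data lie in a given $\Aut(G)$-orbit fall into finitely many orbit equivalence classes.
\end{thm}

Indeed, up to reversing time, such a flow is determined by its free homotopy data and one sign for each of certain Seifert pieces.

\begin{thm}[{\cite[Theorem 1.3]{BC26}}]\label{t:BC}
Let $H<G$ be the group of a hyperbolic JSJ piece. As $\phi$ ranges over the Anosov flows on $M$, the set $\cP(\phi)\cap H$ takes finitely many values.
\end{thm}

\subsection{The modified JSJ decomposition}

Cut $M$ along tori and Klein bottles into hyperbolic pieces and Seifert pieces with hyperbolic base, and let $\cT$ be the dual tree in $\widetilde M$. The group $G$ acts on $\cT$, possibly with inversions. Let $H_v$ be the stabilizer of a vertex $v$, and let $A_e$ be the subgroup fixing both ends of an edge $e$. The group $A_e$ is virtually $\Z^2$.

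\begin{thm}[{\cite{BF13}, \cite[Chapter 6]{BM25}}]\label{t:walls}
The cutting surfaces can be homotoped so that their lifts $W_e$, called \emph{walls}, are properly embedded non-crossing planes with the following properties.
\begin{enumerate}
\item Each $W_e$ is transverse to the flow except along lifts of closed orbits that it contains. Walls meet each other only along such orbits. Any other orbit meets $W_e$ at most once.
\item If $A_e$ contains two independent elements of $\cP(\phi)$, then $W_e$ projects onto a scalloped region, and we call $e$ \emph{scalloped}.
\item Otherwise $A_e$ preserves a unique minimal bi-infinite chain of lozenges $C_e$. The wall projects onto the union of the open lozenges, the sides shared by consecutive lozenges, and the corners at which consecutive lozenges share no side.
\end{enumerate}
\end{thm}

Let $P_v\subset\widetilde M$ be the closed region bounded by the walls at $v$. Let $\Lambda_v\subset\cQ$ be the set of orbits contained in $P_v$. If a periodic orbit crosses a wall, then the walls that it crosses form a geodesic of $\cT$ translated by its stabilizer. Hence the fixed points of an element that fixes a vertex of $\cT$ cross no wall.

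\subsection{Seifert pieces}

For a Seifert vertex $v$, let $h_v$ generate the fiber subgroup and let $\Gamma_v=H_v/\langle h_v\rangle$. The vertex is \emph{periodic} if $h_v\in\cP(\phi)$ and \emph{free} otherwise. We count hyperbolic vertices as non-periodic. Adjacent Seifert vertices have independent fibers, so an edge joining two periodic vertices is scalloped.

\begin{thm}[\cite{BF13}, see also \cite{BFeM}]\label{t:spine}
Let $v$ be periodic. Every point of $\Lambda_v$ is fixed by a power of $h_v$. For each edge $e$ at $v$, take the chain of $e$ fixed by a power of $h_v$. These chains cover a tree of lozenges on which $\Gamma_v$ acts minimally and cocompactly, with finite stabilizers. They are the boundary paths of a thickening of that tree. In particular each lozenge lies on two chains, one through which the flow enters $P_v$ and one through which it exits.
\end{thm}

\begin{thm}[\cite{BF21}]\label{t:free}
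Let $v$ be free. The flow on the piece is a blow-up of a fiberwise cover, of some degree $k_v\geq1$, of the geodesic flow of a hyperbolic orbifold with geodesic boundary. The blow-up only subdivides boundary Birkhoff annuli, each into an odd number of lozenges.
\end{thm}

\section{Transition data}\label{s:data}

\subsection{Bands}

Let $e$ be an edge at $v$. If $e$ is not scalloped, set $C(v,e)=C_e$. If it is, let $C(v,e)$ be its $s$-line when the flow enters $P_v$ through $W_e$, and its $u$-line when the flow exits. Choose a nontrivial $a_{v,e}\in A_e$ fixing all corners of $C(v,e)$ and their half-leaves.

If two consecutive lozenges share a stable side, that half-leaf crosses $W_e$ and converges to their common corner. The corner therefore lies on the side of $W_e$ into which the flow crosses. For a shared unstable side it lies on the other side. Call a corner of $C(v,e)$ \emph{inner} if it lies on $W_e$ or on the side of $v$. In the scalloped case every corner is inner. In the other case inner corners exist, by \ref{Q3}.

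Suppose that $v$ is not periodic. Two peripheral subgroups of $H_v$ meet trivially or in the fiber, so no nontrivial power of $a_{v,e}$ fixes another edge at $v$. It follows that the walls at $v$ are disjoint, that $P_v$ is connected, and that inner corners belong to $\Lambda_v$. The lozenges between two consecutive inner corners, together with their shared sides, form a \emph{band}. A band is either an \emph{entering} $u$-line or an \emph{exiting} $s$-line, according to the direction in which the flow crosses it.

Suppose that $v$ is periodic. An inner corner lies in $\Lambda_v$, or else beyond another wall at $v$ that is preserved by $a_{v,e}$. In both cases $a_{v,e}$ is commensurable with $h_v$, so $C(v,e)$ is the chain of Theorem~\ref{t:spine}. Here we define the bands to be the individual lozenges of $C(v,e)$.

In all cases a band $\cL$ is a product region. We write $I^s(\cL)$ and $I^u(\cL)$ for the open intervals of stable and unstable leaves that cross it.

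\begin{defi}\label{d:data}
The \emph{transition data} of $\phi$ at $v$ consist of:
\begin{enumerate}
\item the $H_v$-set of bands, each labeled by its edge and as entering or exiting, with the relation of being consecutive along a wall;
\item the relation $\cL\cap\cL'\neq\emptyset$ between entering and exiting bands;
\item the set $\cP_v$ of nontrivial elements of $H_v$ with a nontrivial power fixing a point of $\Lambda_v$.
\end{enumerate}
Two data are \emph{isomorphic} if they have the same $\cP_v$ and there is an $H_v$-equivariant bijection of bands preserving (1) and (2).
\end{defi}

\begin{lem}\label{l:nest}
Let $\cL$ be an entering band and $\cL'$ an exiting band at $v$, with $\cL\cap\cL'\ne\emptyset$. If $v$ is periodic, then $\cL=\cL'$ as lozenges. Otherwise $I^s(\cL')\Subset I^s(\cL)$ and $I^u(\cL)\Subset I^u(\cL')$.
\end{lem}

\begin{proof}
Distinct lozenges fixed by the same element are disjoint, which proves the first claim. For the second, let $\cL$ lie on $W_e$ and $\cL'$ on $W_{e'}$, so that $e\neq e'$. Compare the two intervals $I^s$ along an unstable leaf through a point of $\cL\cap\cL'$. The element $a=a_{v,e}$ acts on $I^s(\cL)$ as a translation. If $I^s(\cL')$ contained an end of $I^s(\cL)$, some stable leaf would cross both $\cL'$ and $a\cL'$. Orbits in a stable leaf are forward asymptotic, so they leave $P_v$ through the same wall. This gives $ae'=e'$, which is false. The other inclusion is symmetric.
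\end{proof}

\subsection{Free homotopy data from bands}

A \emph{passage} is a sequence of bands $\cL_0,\cL_0',\cL_1,\cL'_1,\dots,\cL_r$, with $r\ge1$, in which consecutive terms intersect. We require that $\cL_i$ enters and $\cL_i'$ exits the same piece, and that $\cL_{i+1}$ enters the next piece through the wall of $\cL_i'$.

\begin{prop}\label{p:passage}
An element $g\neq1$ belongs to $\cP(\phi)$ if and only if a nontrivial power of $g$ lies in some $\cP_v$ or maps the first term of a passage to its last term.
\end{prop}

\begin{proof}
Let $g$ fix $z$. If $z$ crosses no wall, a power of $g$ lies in some $\cP_v$. Otherwise $g$ translates the geodesic of walls crossed by $z$. Then $z$ is not on a leaf of a corner of any chain, so it lies in a band on each side of each of these walls. These bands give a passage.

Conversely, consider a passage with $\cL_r=g^m\cL_0$. If the wall of $\cL_i'$ is not scalloped, then $\cL_i'$ and $\cL_{i+1}$ share a lozenge, so $I^s(\cL_{i+1})\subset I^s(\cL_i')$. If it is scalloped, then $I^s(\cL_{i+1})\Subset I^s(\cL_i')$. The passage involves a non-periodic vertex or a scalloped edge, so Lemma~\ref{l:nest} gives $g^mI^s(\cL_0)\Subset I^s(\cL_0)$. Thus $g^m$ preserves a leaf, and $g\in\cP(\phi)$ by \ref{Q1}.
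\end{proof}

\begin{lem}\label{l:index}
Let $H'\lhd H_v$ have finite index. If a family of transition data at $v$ is finite up to $H'$-equivariant isomorphism, then it is finite up to isomorphism.
\end{lem}

\begin{proof}
The set $\cP_v$ is determined by $\cP_v\cap H'$. We may therefore suppose that the data are carried by one $H'$-set of bands, with actions $\rho_i$ of $H_v$ extending that of $H'$. Let $Z$ be the group of automorphisms of the data that commute with $H'$ and preserve each wall. It acts on each sequence of bands by translations, so it is finitely generated and abelian. The map $k\mapsto\rho_i(k)\rho_0(k)^{-1}$ is a cocycle of $H_v/H'$ with values in $Z$. Cohomologous cocycles give isomorphic data, and $H^1(H_v/H';Z)$ is finite.
\end{proof}

\section{Finiteness of gluings}\label{s:glue}

Let $\Phi$ be as in Theorem~\ref{t:glue}. We may split $\Phi$ into finitely many subfamilies and treat each separately. So we assume that the data at each hyperbolic vertex are constant, and that each Seifert vertex is periodic for all the flows or free for all of them.

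An automorphism of $H_v$ is \emph{boundary-trivial} if it agrees on each $A_e$ with a conjugation in $H_v$. It extends to an automorphism of $G$ that acts by conjugations on the other vertex groups, outside the orbit of $v$.

\subsection{Free pieces}

For a free vertex $v$, Theorem~\ref{t:free} gives an action $\rho$ of $H_v$ on $\R$ that normalizes the integer translations. It lifts the action of $\Gamma_v$ on the circle at infinity of a finite area hyperbolic structure on the base, and $h_v$ translates by $k_v$. The transition data are those of the geodesic model, so they are determined by $\rho$, as follows. All inner corners lie on the walls. The exiting bands of $e$ correspond to the fixed points of $\rho(a_{v,e})$, and the entering bands to the unit intervals between them. Two bands intersect when the point lies in the interval. Finally, $\cP_v$ consists of the nontrivial elements with a fixed point in $\R$.

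\begin{lem}\label{l:k}
The degrees $k_v$, and the slopes of the elements $a_{v,e}$ for $v$ free, take finitely many values on $\Phi$.
\end{lem}

\begin{proof}
If $M$ is Seifert, $k_v$ is determined by the Euler number. Otherwise pass to a finite cover in which $M$ is oriented and each Seifert piece is a product $\Sigma_v\times S^1$ with $\Sigma_v$ oriented. The translation number of $\rho$ restricts to a homomorphism $\theta_v$ on the group of each boundary torus $T$. It counts exiting bands, its kernel is the periodic slope, and $\theta_v(h_v)=k_v$. If $c_T$ are the boundary curves of $\Sigma_v$, the relative Euler number of a Fuchsian action gives
\begin{equation}\label{e:euler}
\sum_{T}\theta_v(c_T)=\varepsilon_v|\chi(\Sigma_v)|,\qquad \varepsilon_v=\pm1 .
\end{equation}
The sign $\varepsilon_v$ records whether the model flow is positively or negatively skew for the orientation of $M$. It can be read from the end lozenges of any band.

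If $T$ joins $v$ to a non-free vertex, its periodic slope is fixed. It is the fiber of a periodic neighbor, or it is given by the data of a hyperbolic neighbor.

Suppose that $T$ joins $v$ to a free vertex $w$. Every corner of its chain is inner for $v$ or for $w$, hence lies on the wall. So the bands on both sides are the same single lozenges. Therefore $\varepsilon_v=\varepsilon_w$, and $\theta_w=\pm\theta_v$ on $T$. We may assume that all these signs are constant on $\Phi$.

Take two flows of $\Phi$, with invariants $\theta_v,k_v$ and $\theta_v',k_v'$, and a connected component $V$ of the union of the free pieces. By \eqref{e:euler},
\[
\sum_{v\subset V}\sum_{T}\langle\theta_v\wedge\theta_v',T\rangle
=\sum_{v\subset V}\sum_T\bigl(\theta_v(c_T)k_v'-k_v\theta_v'(c_T)\bigr)
=\pm\sum_{v\subset V}|\chi(\Sigma_v)|(k'_v-k_v).
\]
On the left, each interior torus appears twice with opposite orientations. On each torus of $\partial V$, the forms $\theta_v$ and $\theta'_v$ have the same kernel. So the left side vanishes, and $\sum|\chi(\Sigma_v)|k_v$ is constant on $\Phi$. This bounds the degrees. On an interior torus, $\theta_v$ is determined by $\theta_v(h_v)=k_v$ and $\theta_v(h_w)=\pm k_w$, which bounds the slopes.
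\end{proof}

\begin{lem}\label{l:freefinite}
The data at a free vertex are finite up to isomorphism and boundary-trivial automorphisms.
\end{lem}

\begin{proof}
Fix $k_v$ and the slopes. Up to reversing the orientation of the circle, two actions $\rho,\rho'$ lift the same action of $\Gamma_v$ and agree on $h_v$. They then differ by a cocycle $c\in Z^1(\Gamma_v;\Z)$, where $\Gamma_v$ acts on $\Z$ as it does on $\langle h_v\rangle$. Since the slopes agree, $c$ restricts to a torsion class on each peripheral subgroup.

The cocycles with this property form a finitely generated abelian group. Those of the form $k_vc'$, with $c'$ a coboundary on each peripheral subgroup, have finite index in it. For these, $\rho'=\rho\circ\alpha$, where $\alpha(g)=h_v^{c'(g)}g$ is boundary-trivial.
\end{proof}

\subsection{Periodic pieces}

\begin{lem}\label{l:perfinite}
The data at a periodic vertex are finite up to isomorphism and boundary-trivial automorphisms.
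\end{lem}

\begin{proof}
The data are determined by the tree of Theorem~\ref{t:spine} with its labeled chains. We first bound the number of orbits of its vertices. The group $\Gamma_v$ is virtually free and acts minimally with finite stabilizers, so its Euler characteristic bounds the number of orbits of vertices of valence at least $3$.

Let $x$ have valence $2$. Its two lozenges are consecutive on two chains. If they share no side, then $x$ lies on both walls. If they share a side, then they enter through one wall and exit through the other, so $x$ lies strictly beyond one of the two walls. In either case we obtain an edge $e=vw$ that is not scalloped and such that $x$ is an inner corner of $C(w,e)$. Then $w$ is not periodic. The number of orbits of such corners is bounded, by hypothesis if $w$ is hyperbolic and by Lemma~\ref{l:k} if $w$ is free.

There are thus finitely many possibilities for the quotient graph of finite groups and for the closed paths given by the chains. So the data are finite up to the group $\mathcal A$ of automorphisms of $\Gamma_v$ that preserve each peripheral conjugacy class.

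It remains to lift a finite index subgroup of $\mathcal A$ to boundary-trivial automorphisms. As $\Gamma_v$ is virtually free, the class of the extension $H_v\to\Gamma_v$ is torsion. So $H_v$ embeds with finite index in $\Z\rtimes\Gamma_v$. For $\alpha$ in a finite index subgroup of $\mathcal A$, the map $\mathrm{id}\rtimes\alpha$ is an automorphism, it preserves $H_v$, and it agrees on each $A_e$ with a conjugation in $\Z\rtimes\Gamma_v$. There are finitely many such maps $A_e\to H_v$ up to conjugation in $H_v$. Hence a further subgroup of finite index is boundary-trivial.
\end{proof}

\subsection{Proof of Theorem~\ref{t:glue} and Corollary~\ref{c:cover}}

\begin{proof}[Proof of Theorem~\ref{t:glue}]
By Lemmas~\ref{l:freefinite} and~\ref{l:perfinite}, after composing the actions with automorphisms of $G$ we may assume that the data are constant at every vertex. By Proposition~\ref{p:passage}, $\cP(\phi)$ is then determined once we know, for each edge $e=vw$, which bands of $v$ meet which bands of $w$ on $W_e$.

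The edge is scalloped exactly when $a_{v,e}$ and $a_{w,e}$ are independent, and this is determined by the data. In that case all pairs of bands meet.

Otherwise two bands meet when they share a lozenge of $C_e$. Every corner of $C_e$ is inner for $v$ or for $w$, and at a periodic vertex the bands are lozenges. So the number of $A_e$-orbits of lozenges is bounded. There are thus finitely many possibilities for the action of the stabilizer of $e$ on the sequence $C_e\cong\Z$, and we fix one. What remains, for each half-edge $(v,e)$, is the monotone $A_e$-equivariant surjection from $C_e$ to the bands of $v$ on $W_e$.

If $A_e$ contains a reflection of $C_e$, there are finitely many such maps. If not, $A_e$ acts by translations and some central element $t$ acts nontrivially: take the product of the conjugates of a nontrivially acting element of a normal subgroup $\Z^2$. The maps are then finite in number up to composition with powers of $t$. Consider the graph of groups of the subdivided tree. Its Dehn twist by $t$ along $(v,e)$ is an automorphism of $G$ that realizes this composition and changes none of the other data. Applying such twists for each orbit of half-edges leaves finitely many possibilities for $\cP(\phi)$.
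\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cover}]
We may assume that the cover is regular. Orbit equivalences permute its hyperbolic pieces. By Mostow rigidity, there are finitely many isomorphisms between the groups of these pieces, up to conjugation. So the lifts have finitely many transition data on each hyperbolic piece. By Lemma~\ref{l:index}, so do the original flows. Apply Theorems~\ref{t:glue} and~\ref{t:BFM}.
\end{proof}

\section{Anosov flows on hyperbolic pieces}\label{s:hyp}

In this section $\phi$ is Anosov and $v$ is a hyperbolic vertex with at least one edge. We write $H=H_v$, $P=P_v$ and $\Lambda=\Lambda_v$. To prove Theorem~\ref{t:hyp}, Lemma~\ref{l:index} allows us to pass to the cover given by $G\to H_1(M;\Z/2)$. So $G$ preserves orientations of both foliations of $\cQ$.

We draw stable leaves horizontally and unstable leaves vertically, and call the quadrants at a point NE, NW, SW and SE. A lozenge is \emph{positive} if it occupies the NE and SW quadrants of its corners, and \emph{negative} otherwise. We use the non-corner criterion \cite[Lemma 2.4.7]{BM25}: a lozenge contains no corner of a lozenge of the opposite sign.

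The fixed points of a non-peripheral element of $H$ lie in $\Lambda$, because that element fixes no other vertex of $\cT$. We call such points non-peripheral.

\subsection{The maximal invariant set}

Let $\Lambda^s$ and $\Lambda^u$ be the unions of the stable and unstable leaves through $\Lambda$. At an inner corner there are three possible pictures:
\begin{itemize}
\item two entering lozenges that share a stable side;
\item two exiting lozenges that share an unstable side;
\item one entering and one exiting lozenge in opposite quadrants. We call such a corner \emph{diagonal}.
\end{itemize}

\begin{lem}\label{l:lambda}
\begin{enumerate}
\item We have $\Lambda^s\cap\Lambda^u=\Lambda$. A leaf of $\Lambda^s$ crosses no exiting band. Each of its points lies in $\Lambda$, in an entering band, or on a half-leaf of an inner corner that misses $\Lambda$. The symmetric statement holds for $\Lambda^u$.
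\item An open half-leaf of a periodic point $y\in\Lambda$ misses $\Lambda$ if and only if $y$ is an inner corner and the half-leaf is a stable side of an entering band or an unstable side of an exiting band.
\item If $\Lambda$ is the disjoint union of two closed sets and no leaf meets both, then one of them is empty.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An orbit in $\Lambda^s$ is forward asymptotic to $\Lambda$. So it eventually stays in $P$, unless it converges from outside to a diagonal corner. In the past it either stays in $P$ or enters through a wall. The claims follow, because the leaves of a corner cross no lozenge of its own chain and meet no leaf of another corner of that chain.

(2) The half-leaves listed either lie outside $P$ or cross the wall, so they miss $\Lambda$. Conversely, let a half-leaf of $y$ miss $\Lambda$. If it lies outside $P$ near $y$, then $y$ is a diagonal corner and the half-leaf is one of those listed. Otherwise each of its orbits crosses a wall at $v$, and by connectedness this is a single wall $W_e$. The stabilizer of $y$ preserves $W_e$, so the half-leaf is a shared side in $C(v,e)$.

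(3) By (2), a leaf through $\Lambda$ crosses each band and meets leaves of both its corners. So the two corners lie in the same set. By Lemma~\ref{l:nest}, if two bands intersect then a side of one meets a side of the other, so their corners lie in the same set. Assign each orbit that crosses a wall at $v$ to the set containing the corners of its band, or of the two bands it separates.

If such an orbit is close to $y\in\Lambda$ and exits $P$, its stable leaf meets $u(y)$ in $\Lambda^u\ssm\Lambda$. By (1), it is assigned to the same set as $y$. The same holds if it enters $P$. We obtain a partition of the connected set $P$ into two open sets.
\end{proof}

By (1), $\Lambda$ defines a compact locally maximal hyperbolic set in $\widetilde M/H$. We identify its invariant subsets with $H$-invariant subsets of $\Lambda$. We recall two facts about a basic set $B$ that is not a closed orbit (see \cite{BB02}). First, modulo $H$, only finitely many stable leaves of $B$ are isolated on one side among the stable leaves of $B$, and they are periodic. Second, both unstable half-leaves of a non-periodic point of $B$ meet $B$.

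\begin{lem}\label{l:basic}
The set $\Lambda$ is a single basic set, and it is not a closed orbit.
\end{lem}

\begin{proof}
Let $B$ be a basic set of $\Lambda$ that is preceded by no other, and let $Y$ be the union of its stable leaves. Then $Y\cap\Lambda=B$. By Lemma~\ref{l:lambda}(2), every periodic point of $\Lambda$ has a stable half-leaf that meets $\Lambda$, so $B$ is not a closed orbit. By Lemma~\ref{l:lambda}(3), it suffices to show that the unstable leaves of $B$ contain no point $w\in\Lambda\ssm B$.

Suppose that one does. Then $w$ lies in a component of the complement of $B$ in an unstable leaf. That component has an endpoint $y'\in B$, say below $w$. The leaf $s(y')$ is isolated from above in $Y$, so it contains a periodic point $y_0$. Let $g$ generate the stabilizer of $y_0$ in $H$. Moving to a nearby unstable leaf of $B$ if necessary, we may assume that $y'\neq y_0$. Let $r$ be the half-leaf of $s(y_0)$ containing $y'$.

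Above every $p\in r$, the leaf $u(p)$ meets $Y$. If $p\in\Lambda$, this holds because $p$ is a non-periodic point of $B$. Otherwise $p$ lies in an entering band on some wall $W_e$, and the translates of $s(y_0)$ by powers of $a_{v,e}$ cross that band above $p$. The first leaf of $Y$ above $p$ is locally constant in $p$, hence constant on $r$, hence $g$-invariant. So it is $s(y_1)$ for some $y_1\in\Fix(g)$. By \ref{Q2}, the points $y_0$ and $y_1$ are joined by an $s$-line, which contains $w$.

The leaf $s(y_1)$ is isolated from below in $Y$. Consider its half-leaf that does not bound this $s$-line. If it meets $\Lambda$, the same argument gives an $s$-line from $y_1$ to a new point $y_2\in\Fix(g)$. If it does not, then $y_1$ is an inner corner and we stop. Continuing in both directions gives a path without backtracking in the tree $\Fix(g)$.

If the path stops at both ends, then its ends are inner corners of chains $C(v,e)$ and $C(v,e')$ fixed by $g$. So $e=e'$, and the path lies in $C(v,e)$.

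Otherwise, the construction is reversible and has finitely many states modulo $H$. So the path is bi-infinite and is translated by some $k\in H$, which commutes with $g$. Then $\langle g,k\rangle\cong\Z^2$ lies in some $A_e$ with $e$ at $v$, and the path is a chain of $e$.

In both cases the orbit $w$ crosses $W_e$, which contradicts $w\in\Lambda$.
\end{proof}

Consequently $H$ has a dense orbit in $\Lambda$, and periodic points are dense. The $H$-orbit of each leaf of $\Lambda^s$ is dense among the leaves of $\Lambda^s$, and likewise for $\Lambda^u$. The homoclinic points of any periodic point are dense.

\subsection{Detecting intersections of leaves}

\begin{lem}\label{l:limit}
Let $g\in\cP(\phi)$. Let $l$ be a stable leaf and $m$ an unstable leaf, neither invariant under $g$. Then $g^nl$ meets $m$ for all large $n$ if and only if there is $c\in\Fix(g)$ such that $l$ meets $u(c)$, $m$ meets $s(c)$, and $g$ contracts $u(c)$.
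\end{lem}

\begin{proof}
The condition is clearly sufficient. Conversely, for large $n$ the leaves $g^nl$ form a monotone sequence crossing both $m$ and $g^{-1}m$. By \ref{Q4}, they accumulate on a leaf that meets an unstable leaf $m'$ lying weakly between $m$ and $g^{-1}m$.

The limit leaves of the sequence form a $g$-invariant ordered family of nonseparated leaves. We claim that $g$ fixes each of them. This is clear if the family is finite. If it is infinite, it bounds a scalloped region, and $g$ fixes the corners of one of its lines by \ref{Q3}. That line is not the $s$-line, since the leaves $g^nl$ would be trapped between its stable sides. So it is the $u$-line, and the claim follows.

Thus $m'$ meets a limit leaf $s(c)$ with $c\in\Fix(g)$. Then $s(c)$ meets every $g^jm'$, and hence $m$. As $g^nl\to s(c)$, the leaf $l$ meets $u(c)$ and $g$ contracts $u(c)$.
\end{proof}

Let $z\in\Lambda$ be fixed by $g\in H$, with $g$ contracting $u(z)$. Suppose that $k\in H$ and that $k\,s(z)$ meets $u(z)$ at a point $y\ne z$. For large $n$, the element $g^nk$ maps a small interval of stable leaves around $s(z)$ into itself. Its inverse does the same to a small interval of unstable leaves around $k^{-1}u(z)$. Therefore:
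\begin{itemize}
\item[($*$)] for large $n$, $g^nk$ fixes a point of $\Lambda$, whose $H$-orbit comes arbitrarily close to both $y$ and $z$ as $n\to\infty$.
\end{itemize}
If $g$ is peripheral, then $k$ is not in the peripheral subgroup of $g$, and the traces of $g^nk$ in $\mathrm{SL}_2(\mathbb C)$ are unbounded. So $\Lambda$ contains non-peripheral periodic points.

We say that $(z,g)$ is \emph{detecting} if, for every $k\in H$,
\begin{equation}\label{e:detect}
k\,s(z)\cap u(z)\neq\emptyset\quad\Longleftrightarrow\quad g^nk\in\cP(\phi)\text{ for all large }n .
\end{equation}
The implication from left to right always holds.

Call a quadrant at $y$ \emph{full} if every stable leaf meeting its unstable side intersects every unstable leaf meeting its stable side. For each of the four quadrants, fullness is a closed $H$-invariant condition on $y$. A quadrant occupied by a lozenge with corner $y$ is full. For periodic $y$ the converse holds: Lemma~\ref{l:limit}, applied to an element expanding $u(y)$, gives a second fixed point, and by \ref{Q2} the two are joined by a single lozenge.

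Since $H$ has a dense orbit in $\Lambda$, one of two cases occurs. Either the set $O\subset\Lambda$ of points with no full quadrant is open and dense, or some quadrant is full at every point of $\Lambda$.

\begin{lem}\label{l:generic}
If $z\in O$ is periodic, then $(z,g)$ is detecting.
\end{lem}

\begin{proof}
The point $z$ is not a corner. So $\Fix(g)=\{z\}$, and no other leaf is nonseparated from $s(z)$ or from $u(z)$. Suppose that $k\,s(z)$ misses $u(z)$. Take an unstable leaf $m$ meeting $s(z)$, on the same side of $u(z)$ as $k\,s(z)$. The leaves $g^{-n}m$ converge only to $u(z)$. By Lemma~\ref{l:limit}, one of them, $m_0$, is disjoint from $k\,s(z)$ and separates it from $u(z)$. In the same way there is a stable leaf $l_0$ meeting $u(z)$, disjoint from $k^{-1}m_0$, that separates $k^{-1}m_0$ from $s(z)$.

Let $F$ be the closed half-plane bounded by $l_0$ that contains $z$. Let $D$ be the closed half-plane bounded by $m_0$ that does not contain $z$. Then $kF\subset\operatorname{int}D$. Since no quadrant at $z$ is full, $g^nm_0$ misses $l_0$ for large $n$, and then $g^nD\subset\operatorname{int}F$.

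Thus $w=g^nk$ maps $F$ into itself, and the unstable leaf $g^nm_0$ separates $l_0$ from $wl_0$. So no unstable leaf meets two of the nested leaves $w^jl_0$, and these leaves accumulate nowhere. If $w$ had a fixed point, a path from it to $l_0$ would meet infinitely many of them. Hence $w\notin\cP(\phi)$.
\end{proof}

\begin{lem}\label{l:skew}
If some quadrant is full at every point of $\Lambda$, then $(z,g)$ is detecting for every non-peripheral periodic $z$.
\end{lem}

\begin{proof}
Choose the orientations so that the quadrant is NE. Every periodic point of $\Lambda$ then has a positive lozenge in its NE quadrant. By the non-corner criterion, no negative lozenge meets $\Lambda$. For the same reason, $\Lambda$ cannot accumulate on a corner $x$ of a negative lozenge from inside the SW quadrant of $x$. By Lemma~\ref{l:lambda}, this excludes two configurations at an inner corner:
\begin{enumerate}[(a)]
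\item an entering lozenge in the SE quadrant;
\item two exiting lozenges in the NE and NW quadrants.
\end{enumerate}

\smallskip\noindent\textbf{Step 1.} \emph{All inner corners are diagonal, and the end lozenges of all bands are positive.}

Walk along a chain $C(v,e)$ and record, at the beginning and at the end of each band, whether we are moving up or down. This sequence is periodic. If it is not constant, it changes somewhere from down to up. It does not change along an exiting band. A change from down to up along an entering band gives (a) at its left corner, and such a change at an inner corner gives (b). So the sequence is constant.

By symmetry the horizontal direction is constant too. So all inner corners are diagonal, and all end lozenges along the chain have the same sign. If that sign were negative, an entering band would give (a).

\smallskip\noindent\textbf{Step 2.} \emph{The set $J$ of stable leaves that meet $\Lambda^u$ is a line in the leaf space.}

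The set $J$ is open, and it is connected by Lemma~\ref{l:lambda}(3). It consists of the leaves of $\Lambda^s$ and the leaves crossing exiting bands. We must show that it is Hausdorff. Suppose that $l_1,l_2\in J$ are distinct and nonseparated. By \ref{Q3}, they contain periodic points $x_1,x_2$ joined by a $u$-line of even length. The leaves crossing this line converge to $l_1$ and $l_2$.

Suppose first that leaves of $\Lambda^s$ converge to them from that side. Then $x_1,x_2\in\Lambda$. One end lozenge $L$ of the line is negative, say the one at $x_1$. A leaf of $\Lambda^s$ crosses $L$, and $L$ misses $\Lambda$. So $L$ is the end lozenge of an entering band with corner $x_1$, which contradicts Step 1.

Otherwise, take leaves $m_1,m_2$ of $\Lambda^u$ meeting $l_1,l_2$, outside the half-leaves of Lemma~\ref{l:lambda}(2). Just before reaching $l_j$, the leaf $m_j$ runs in an exiting band. These two bands are crossed by common stable leaves, so they lie on the same wall and meet a common $u$-line of its chain. By Step 1 they are equal. Then $m_1$ meets both $l_1$ and $l_2$, which is impossible.

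\smallskip\noindent\textbf{Step 3.} Collapse the closure of $I^s(\cL')$ in $J$ to a point, for each exiting band $\cL'$. We obtain a line $\R^s$ on which $H$ acts minimally. Define $\R^u$ in the same way.

For a non-peripheral periodic point $z$, let $\sigma z\in\Lambda$ be the opposite corner of its NE lozenge. The map $u(z)\mapsto s(\sigma z)$ is nondecreasing. It suffices to check this for $u(z)<u(z')$ meeting a common leaf of $J$. If $s(\sigma z')<s(\sigma z)$, then $u(z)$ would meet $s(\sigma z')$. But $s(\sigma z')$ lies entirely to the right of $u(z')$, so this cannot happen. Symmetrically, $s(z)\mapsto u(\sigma z)$ is nondecreasing.

So $s(z)\mapsto s(\sigma^2z)$ is a nondecreasing $H$-equivariant map on a dense subset of $\R^s$. By minimality it extends to a homeomorphism without fixed points that commutes with $H$. Choose a coordinate in which it is the unit translation, with $s(z)=0$ and $s(\sigma z)=t\in(0,1)$.

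The fixed set of $g$ is $\Z\cup(t+\Z)$. The leaves meeting $u(z)$ fill the interval $(t-1,t)$, which $g$ attracts to $0$. Suppose that $k\cdot0\notin(t-1,t)$. We cannot have $k\cdot 0\in t+\Z$: in that case $g$ would fix $kz$, so $k$ would commute with $g$ and fix $z$. Hence $k\cdot0\in(t-1,t)+j$ with $j\ne0$. For large $n$, the element $g^nk$ then has translation number $j$.

By Step 1 no edge at $v$ is scalloped. So every element of $\cP(\phi)\cap H$ has a fixed point in $\Lambda$, hence in $\R^s$. Therefore $g^nk\notin\cP(\phi)$.
\end{proof}

\begin{lem}\label{l:common}
Let $\phi_1,\dots,\phi_r$ have the same set $\cP(\phi_i)\cap H$. After reversing time in some of them, there are a non-peripheral $g\in H$ and points $z_i$ such that $(z_i,g)$ is detecting for $\phi_i$, for each $i$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:skew}, we need only consider the flows for which $O$ is dense. Suppose that $g$ is non-peripheral and has a fixed point $z_i\in O_i$ for each $i<j$. Let $z_j$ be a fixed point of $g$ for $\phi_j$. Reverse time where necessary so that $g$ contracts each $u(z_i)$.

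Choose $k$ such that $k\,s(z_j)$ meets $u(z_j)$ at a point of $O_j\ssm\{z_j\}$. By ($*$), $g^nk$ is periodic for large $n$, with a fixed point in $O_j$. By Lemma~\ref{l:generic}, $k\,s(z_i)$ meets $u(z_i)$ for each $i<j$. By ($*$) again, $g^nk$ has a fixed point in each $O_i$. It is non-peripheral, because the fixed points of peripheral elements are corners. Replace $g$ by $g^nk$ and continue.
\end{proof}

\subsection{Proof of Theorems~\ref{t:hyp} and~\ref{t:anosov}}

\begin{proof}[Proof of Theorem~\ref{t:hyp}]
If $v$ has no edge there is nothing to prove. Each $A_e$ has at most two periodic slopes, so we may assume that $a_{v,e}$ is the same for all the flows. Then so is $\cP_v$. Fix one flow $\phi_1$ of the family. We bound, in terms of $\phi_1$ alone, the number of data in any finite subfamily $\phi_1,\dots,\phi_r$. Reversing time costs a factor of $2$.

Apply Lemma~\ref{l:common}, and set $\cS=H\cdot s(z_i)$ and $\cU=H\cdot u(z_i)$. The stabilizer of $z_i$ in $H$ is the centralizer of $g$, so these $H$-sets do not depend on $i$. By \eqref{e:detect}, neither does the relation ``$l$ meets $m$'' between $l\in\cS$ and $m\in\cU$. We reconstruct the transition data from this relation.

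\smallskip\noindent\textbf{Step 1.} \emph{A graph for each wall.}
Fix an edge $e$ at $v$, and write $A_e=\langle a,b\rangle$ with $a$ a generator of the slope of $a_{v,e}$. Say that $l\in\cS$ and $m\in\cU$ are \emph{adjacent} if $a^nl$ meets $m$ for all $n\gg0$, or for all $n\ll0$. Discard the leaves with no neighbor, and identify leaves that have the same neighbors. This gives a graph $\cG_e$ with an action of $A_e$, and it does not depend on $i$.

Now fix one of the flows. Let $F(l)$ be the set of $c\in\Fix(a)$ such that $l$ meets $u(c)$, and define $F(m)$ symmetrically. By \ref{Q2}, these sets are paths in the tree $\Fix(a)$. By Lemma~\ref{l:limit}, $l$ and $m$ are adjacent exactly when $F(l)\cap F(m)\ne\emptyset$. A point of this intersection lies in $\Lambda$, since it is a limit of points of $\Lambda^s\cap\Lambda^u$.

Let $\cL$ be an entering band of $W_e$, with corners $x_-$ and $x_+$. Let $\alpha$ be the set of leaves of $\cS$ that cross $\cL$. It is nonempty, by Lemma~\ref{l:lambda}(2) and density. Removing a lozenge of $\cL$ cuts the tree into two sides. For $m\in\cU$, the path $F(m)$ lies on one side, because $m$ does not cross $\cL$. For $l\in\cS$, the path $F(l)$ meets both sides exactly when $l\in\alpha$.

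The leaves of $\alpha$ have the same $F(l)$, and they are adjacent to leaves of $\cU$ meeting $s(x_-)$ and to leaves of $\cU$ meeting $s(x_+)$. Hence $\alpha$ is exactly one vertex of $\cG_e$. Every other vertex lies on one side, and every path from one side to the other passes through $\alpha$. Exiting bands give vertices with the same property.

\smallskip\noindent\textbf{Step 2.} \emph{Finitely many choices for the bands.}
Consecutive bands are adjacent in $\cG_e$, or else have a common neighbor given by a leaf that meets a leaf of their common corner. So the bands of $\phi_1$ lie in a connected $A_e$-invariant subgraph $\cG'_e$. Modulo $A_e$, it has at most twice as many vertices as $\phi_1$ has bands on $W_e$.

Let $\alpha$ be a band of $\phi_i$ and $\xi$ a vertex of $\cG_e'$. For large $n$, the vertices $b^{n}\xi$ and $b^{-n}\xi$ lie on opposite sides of $\alpha$. So $\alpha\in\cG_e'$. The bands of $\phi_i$ on $W_e$ thus form an $A_e$-invariant set of vertices of $\cG'_e$, and the number of such sets is bounded in terms of $\phi_1$. Their order along the wall is determined by the way they separate each other in $\cG_e$.

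\smallskip\noindent\textbf{Step 3.} \emph{The intersection relation.}
Let $\cL$ and $\alpha$ be as in Step 1, with $b$ translating from $x_-$ towards $x_+$. Let $\cL'$ be an exiting band on another wall $W_{e'}$, and let $\beta\subset\cU$ be its vertex in $\cG_{e'}$. Consider the following condition.
\begin{itemize}
\item[($\dagger$)] There are $l\in\alpha$ and $m_-,m_+\in\beta$ such that $m_\pm$ meets $l$, is adjacent to $\alpha$ in $\cG_e$, and is connected in $\cG_e\ssm\{\alpha\}$ to $b^{\pm n}\alpha$ for large $n$.
\end{itemize}
Suppose that $\cL$ meets $\cL'$. By Lemma~\ref{l:nest}, the leaves $u(x_\pm)$ cross $\cL'$. Leaves of $\cU$ that are close to $u(x_\pm)$, on the side away from $\cL$, then satisfy ($\dagger$).

Conversely, assume ($\dagger$). Choose $c_\pm\in F(l)\cap F(m_\pm)$. It lies on the side of $x_\pm$ in the tree. The leaves $l$, $s(c_-)$, $u(c_-)$ and $m_-$ bound a rectangle. The side of this rectangle on $l$ cannot cross $\cL$, since $u(x_+)$ would then meet $s(c_-)$. The same holds for $m_+$. So $m_-$ and $m_+$ meet $l$ on opposite sides of $\cL$, and $I^u(\cL)\subset I^u(\cL')$.

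The symmetric condition ($\dagger'$) is likewise necessary for $\cL$ to meet $\cL'$, and it implies $I^s(\cL')\subset I^s(\cL)$. The two inclusions together imply $\cL\cap\cL'\neq\emptyset$. So the bands intersect exactly when ($\dagger$) and ($\dagger'$) both hold, and these conditions do not depend on $i$.

The data of $\phi_i$ are therefore determined by the choices in Step 2, made for finitely many orbits of edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:anosov}]
By Theorems~\ref{t:BC} and~\ref{t:hyp}, the Anosov flows on $M$ have finitely many transition data on each hyperbolic piece. Apply Theorem~\ref{t:glue}.
\end{proof}

\section{Singular orbits}\label{s:sing}

In this section $M$ is oriented and has a fixed triangulation with $F$ triangles. A flow has \emph{no rotation} if the stabilizer of each singular point of $\cQ$ fixes all its half-leaves. In that case, let $N$ be the exterior of the singular orbits. Each torus of $\partial N$ has a basis consisting of the meridian $\mu$ and the curve $\delta$ cut out by a stable half-leaf.

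We use two properties of $3$-manifold groups (see \cite{AFW15,Ham01}). A nontrivial element of $G$ is an $n$-th power for only finitely many $n$. Cyclic subgroups are separable, so finitely many nontrivial elements have orders divisible by any prescribed integer in some finite quotient.

\subsection{A degree one map}

Let $\Sigma\subset\cQ$ be the set of singular points, and suppose that $\phi$ has no rotation. Choose equivariantly, for each $\sigma\in\Sigma$, a \emph{tripod} $Y_\sigma$ made of three stable half-leaves at $\sigma$, which we call its \emph{legs}. The tripods are pairwise disjoint, and each cuts $\cQ$ into three \emph{sectors}.

Move the vertices of the triangulation off the singular leaves. Say that $\sigma$ is the \emph{center} of a lifted triangle if its vertices project to three different sectors of $Y_\sigma$. A triangle has at most one center, because any other tripod lies in a single sector of $Y_\sigma$.

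If $\sigma$ is the center of a face of a tetrahedron, it is the center of exactly one other face. Join the two faces by a standard arc, labeled $\sigma$. Each tetrahedron contains at most two arcs, which we take to be unknotted and unlinked. The arcs project to a link $L\subset M$, and $L$ belongs to a finite list that depends only on the triangulation. Let $X$ be its exterior.

\begin{prop}\label{p:link}
There is a map $f\colon M\to M$ homotopic to the identity that restricts to a map $(X,\partial X)\to(N,\partial N)$ and sends tubes around $L$ to tubes around singular orbits. On the $j$-th torus of $\partial X$ it satisfies $\mu_j\mapsto\pm\mu$ and $\lambda_j\mapsto d_j\delta$, for some $d_j\in\Z$. Here $\mu_j$ is the meridian, and $\lambda_j$ is one of three longitudes determined by $L$ and the triangulation.
\end{prop}

\begin{proof}
Call a path in $\cQ\ssm\Sigma$ \emph{taut} if it meets at most one leg of each tripod.

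\smallskip\noindent\textbf{Step 1.} \emph{Any two projected vertices are joined by a taut path.}

Given two segments of regular unstable leaves, at most two tripods meet them in different legs. Indeed, among three such tripods, one has its center inside the compact disc bounded by the two segments and the other two tripods, and its third leg cannot leave that disc. Hence a finite union of such segments meets only finitely many tripods in more than one leg. Call these tripods \emph{bad}.

Start with a path made of finitely many segments of regular leaves, and let $Y_\sigma$ be bad. Between its first and last encounters with $Y_\sigma$, reroute the path so that it follows $s(\sigma)$ closely and crosses at most one leg. The new part can be made of regular stable segments and of short subsegments of a fixed finite set of unstable segments, which contains those of the old path. If it is close enough to $s(\sigma)$, it misses the finitely many other tripods that are bad for this set. So no new bad tripod appears, and we conclude by induction.

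\smallskip\noindent\textbf{Step 2.} \emph{Construction of $f$.}

The preimage of $N$ in $\widetilde M$ is homotopy equivalent to $\cQ\ssm\Sigma$, which is aspherical. Define a lift of $f$ equivariantly on the $1$-skeleton by sending edges to taut paths.

A loop in $\cQ\ssm\Sigma$ that misses one leg of every tripod is null-homotopic in $\cQ\ssm\Sigma$. To see this, enclose it in a disc and delete the missed legs of the finitely many singular points in that disc. In the same way, if the only exception is $Y_\sigma$, the loop is homotopic to a power of the meridian of $\sigma$.

Suppose that the vertices of a triangle lie in at most two sectors of a tripod. Then its boundary misses the leg opposite to a sector containing two of them. So the boundary of a triangle without center is null-homotopic, and the boundary of a triangle with center $\sigma$ is a meridian of $\sigma$.

Consider a tetrahedron with two arcs, where the faces $123,124$ have center $\sigma$ and the faces $134,234$ have center $\sigma'$. The quadrilateral $1324$ bounds a disc separating the two arcs. Its image misses a leg of $Y_\sigma$ and a leg of $Y_{\sigma'}$. Any other tripod has three of the vertices in one sector, or separates $\{1,2\}$ from $\{3,4\}$. So the image misses a leg of that tripod too, and it is null-homotopic.

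The exterior $X$ retracts onto the union of the $1$-skeleton, the triangles without center, these discs, and the tetrahedra without arcs. So $f$ extends to a map $X\to N$ that sends meridians to meridians.

The centralizer of a meridian in $\pi_1(N)$ is its peripheral subgroup. Indeed, a centralizing element fixes the corresponding point of $\Sigma$, and the meridian is a basis element of the free group $\pi_1(\cQ\ssm\Sigma)$. We can therefore homotope $f$ to send $\partial X$ to $\partial N$, and then extend it over the tubes. It induces the identity on $G$, so it is homotopic to the identity.

\smallskip\noindent\textbf{Step 3.} \emph{Longitudes.}

Take a lifted component of $L$, with label $\sigma$, and fix a sector of $Y_\sigma$. Each triangle crossed by the component has one vertex in that sector, and these vertices form an edge path. Pushing the component towards this path defines the longitude $\lambda_j$. This push meets no other arc labeled $\sigma$, so its image avoids the orbit $\sigma$. The image of the edge path misses the opposite leg of $Y_\sigma$. Hence $f(\lambda_j)$ has zero algebraic intersection with that half-leaf, and it is a multiple of $\delta$.
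\end{proof}

Since $f$ has degree one, for each singular orbit $c$ we have
\begin{equation}\label{e:deg}
\sum_{j\text{ over }c}\pm d_j=1,
\end{equation}
and the $j$-th component of $L$ is freely homotopic to $c^{d_j}$.

\begin{prop}\label{p:rot}
The number of singular orbits, and their numbers of prongs, are bounded over all pseudo-Anosov flows on $M$. There is a finite cover of $M$ in which the lift of every such flow has no rotation.
\end{prop}

\begin{proof}
Let $\sigma$ be a singular point with $p$ prongs. Let $\gamma$ generate its stabilizer and rotate the prongs with order $q$. The leaf $s(\sigma)$ cuts $\cQ$ into $p$ regions, numbered cyclically.

As for tripods, a lifted triangle has its vertices in three different regions of at most one singular leaf. So at most $F$ orbits of triangles, under $\langle\gamma\rangle$, have this property for $\sigma$. Fix $i$, and consider those triangles that have vertices in region $i$, in region $i+1$, and in a third region. They form at most $3F$ orbits under $\langle\gamma^q\rangle$.

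Pass to a finite cover, depending on the flow, in which there is no rotation. Apply Proposition~\ref{p:link} there, taking for $Y_\sigma$ the three half-leaves that bound the regions $i$ and $i+1$. By \eqref{e:deg}, some lifted component of the link with label $\sigma$ is a line. Its image in $\widetilde M/\langle\gamma^q\rangle$ is an essential loop crossing at most $3F$ triangles.

So $\gamma^{qd}$, for some $d\ne0$, lies in one of finitely many nontrivial conjugacy classes that depend only on the triangulation. This bounds $q$. Such triangles exist for every $\sigma$ and every $i$, so there are at most $F$ singular orbits, and $p\le3Fq$.

Finally, take a finite quotient of $G$ in which these finitely many classes have orders divisible by every possible $q$. The order of $\gamma$ in this quotient is divisible by $q$, so the associated cover has no rotation.
\end{proof}

\subsection{An associated Anosov flow}

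The next lemma is the derived-from-Anosov construction of \cite{FW80,Chr93}.

\begin{lem}\label{l:DA}
Let $\phi$ be a smooth pseudo-Anosov flow with singular orbits and no rotation. There is a smooth flow on $N$, entering along $\partial N$, whose maximal invariant set is hyperbolic and which has the following properties.
\begin{enumerate}
\item On the torus of a $p$-prong orbit there are coordinates $(\vartheta,t)\in\R/p\pi\Z\times\R/\Z$, adapted to $(\mu,\delta)$, in which the stable foliation is the kernel of $\sin\vartheta\,d\vartheta+\kappa\cos\vartheta\,dt$, for some $\kappa>0$.
\item Up to roots and inverses, its closed orbits represent exactly the elements of $\cP(\phi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Near a singular orbit there is a bi-Lipschitz chart, smooth off the orbit, in which $\phi$ is a time change of $\partial_t+\kappa x\partial_x-\kappa y\partial_y$ on each quadrant \cite[Definition 5.9]{AT24}. Replace the last term by $\beta y\partial_y$, where
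\[
\beta=-\kappa+2\kappa\,\omega(x/\epsilon)\,\omega(y/\epsilon).
\]
Here $\omega$ is an even bump function, equal to $1$ near $0$, with $\omega'\ne0$ where $0<\omega<1$. The new field is tangent to the stable foliation of $\phi$, and it is radial near the singular orbit. Removing a thin tube $x^2+y^2<r^2$ gives (1).

Points where $\beta>0$ flow backwards into the tube, and so do points where $\beta=y\partial_y\beta=0$. So $\partial_y(\beta y)<0$ on the maximal invariant set. In the chart, the linearized flow on the normal bundle therefore contracts the stable line and expands the quotient by it. Away from the support of the modification the flow is $\phi$. Changing norms costs a bounded factor at each visit to the support, and each visit is preceded by a time of order $\log(1/\epsilon)$ in the chart. For small $\epsilon$ this gives hyperbolicity.

A new closed orbit is a loop with nontrivial holonomy in a stable leaf of $\phi$, so it represents an element of $\cP(\phi)$. Conversely, consider the stable leaf of a regular closed orbit of $\phi$. A forward orbit of the new flow in this leaf follows $\phi$, apart from small and widely spaced displacements along the leaf. So it stays in a compact part of the leaf, and the Poincar\'e--Bendixson theorem gives a closed orbit. Singular orbits are represented by the closed orbits $x=\beta=0$.
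\end{proof}

For each $p\ge3$, fix a pseudo-Anosov homeomorphism of a closed oriented surface with exactly four singular points, each with $p$ prongs, and with all prongs fixed \cite{MS93}. Let $K_p$ be the exterior of the singular orbits of its suspension. It is a hyperbolic manifold with four boundary tori. Give it the time reversal of the flow of Lemma~\ref{l:DA}.

Now let $\phi$ be as in Lemma~\ref{l:DA}. Take four copies of $N$, and one copy of $K_p$ for each $p$-prong orbit $c$ of $\phi$. Glue the torus of $c$ in the $j$-th copy of $N$ to the $j$-th torus of that copy of $K_p$, by $(\vartheta,t)\mapsto(\vartheta+\pi/2,t)$. This gives a closed orientable manifold $M_\phi$.

The two foliations on each torus are transverse, because $\kappa\cos^2\vartheta+\kappa'\sin^2\vartheta>0$. By \cite[Proposition 1.1]{BBY17}, the glued flow $\phi'$ is Anosov. The gluing tori are transverse to $\phi'$, hence incompressible. So the copies of the manifolds $K_p$ are JSJ pieces of $M_\phi$.

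\begin{prop}\label{p:finiteM}
For fixed $M$, the manifolds $M_\phi$ fall into finitely many homeomorphism types.
\end{prop}

\begin{proof}
We use Liu's theorem \cite{Liu20}: a closed oriented $3$-manifold maps with degree one onto only finitely many closed oriented $3$-manifolds, up to homeomorphism.

Apply Proposition~\ref{p:link}. The link $L$ and its longitudes lie in a finite list, and the prong numbers are bounded by Proposition~\ref{p:rot}. The integers $d_j$ are bounded too, since the $j$-th component of $L$ is either null-homotopic, in which case $d_j=0$, or a $d_j$-th power in $G$. So there are finitely many possibilities, up to homotopy, for the map from four copies of $\partial X$ to the copies of the manifolds $K_p$.

By \eqref{e:deg}, the tori that map to one copy of $K_p$ represent $\pm[\partial K_p]=0$ in $H_2(K_p)$. In dimension $2$, oriented bordism equals homology. So these tori bound a compact oriented $3$-manifold over which the map to $K_p$ extends. Choose such a filling once for each of the finitely many possibilities.

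Gluing these fillings to four copies of $X$ gives a closed oriented manifold from a finite list, with a map to $M_\phi$. On the component containing the first copy of $X$ this map has degree one, as one sees at a point of the first copy of $N$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:end}

By Corollary~\ref{c:cover}, we may replace $M$ by a finite cover. By Proposition~\ref{p:rot}, we may thus assume that $M$ is oriented and that our flows have no rotation. They are transitive, so we may also assume that they are smooth. By Theorem~\ref{t:BFM}, it is enough to show that any infinite sequence $(\phi_i)$ has a subsequence whose free homotopy data lie in one $\Aut(G)$-orbit. For flows without singular orbits this is Theorem~\ref{t:anosov}. So suppose that every $\phi_i$ has singular orbits, with exterior $N_i$.

We first observe that $\cP(\phi_i)$ is the set of nontrivial elements having a power conjugate into the image of $\cP(\phi_i')\cap\pi_1(N_i)$ in $G\ssm\{1\}$. Here $N_i$ denotes the first copy of the exterior in $M_{\phi_i}$. One inclusion is Lemma~\ref{l:DA}(2). For the other, take a loop in $N_i$ that is homotopic in $M_{\phi_i}$ to a closed orbit of $\phi_i'$. Within $N_i$, it is homotopic either to a closed orbit or to a loop in $\partial N_i$. In the second case its image in $G$ is a power of a singular orbit.

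Pass to a subsequence with the same list of prong numbers. By Proposition~\ref{p:finiteM} and Theorem~\ref{t:anosov}, after passing to a further subsequence, there are isomorphisms $\pi_1(M_{\phi_i})\to\pi_1(M_{\phi_1})$ sending $\cP(\phi_i')$ to $\cP(\phi_1')$. The manifolds are Haken, so these isomorphisms are induced by homeomorphisms $g_i$.

Each $g_i$ maps the copies of the manifolds $K_p$ onto hyperbolic JSJ pieces of $M_{\phi_1}$. By Mostow rigidity there are finitely many such maps up to isotopy. After passing to a last subsequence and isotoping, each $g_j^{-1}g_i$ is therefore the identity on these copies. It then maps $N_i$ to $N_j$ and meridians to meridians, so it induces a homeomorphism of $M$. By the observation above, this homeomorphism sends $\cP(\phi_i)$ to $\cP(\phi_j)$. This proves Theorem~\ref{t:main}.\qed

\end{document}
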